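\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\hh}{{\langle h\rangle}}

\begin{document}

\title[Arithmetic sequences maximize Betti numbers]
{Betti Numbers of Monomial Curves are Maximized by Arithmetic Sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\Gamma$ be a numerical semigroup with minimal generators $g_0<\cdots<g_e$. Choose an arithmetic progression containing them, and let $\tG$ be generated by all its terms from $g_0$ to $g_e$. Gimenez, Sengupta and Srinivasan computed the Betti numbers of $k[\tG]$. We prove that, over any field, these numbers bound the Betti numbers of $k[\Gamma]$ and of its tangent cone, and that each nonzero bound is strict unless $\Gamma$ and $\tG$ have the same embedding dimension. This settles the interval completion conjecture and the width conjecture of Herzog and Stamate in all homological degrees. In particular, the $i$-th Betti number of a monomial curve of width $w$ is at most $i\binom{w+1}{i+1}$, as conjectured by Caviglia, Moscariello and Sammartano.
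\end{abstract}

\maketitle

\section*{Introduction}

A monomial curve in affine $3$-space is defined by at most three equations \cite{herzog}, whereas in affine $4$-space the number of equations can be arbitrarily large \cite{bresinsky}. Complete resolutions are known only for special families, and the basic one is given by arithmetic sequences. If $m,m+d,\ldots,m+nd$ minimally generate a numerical semigroup and $m\equiv b\bmod n$ with $b\in[1,n]$, the resolution constructed by Gimenez, Sengupta and Srinivasan in \cite{GSS} shows that the $i$-th Betti number of the semigroup ring is
$$
B_i(n,b):=i\binom{n}{i+1}+
\begin{cases}
(n-b+2-i)\dbinom{n}{i-1}&\text{if } 1\le i\le n-b+1,\\[3mm]
(i-n+b-1)\dbinom{n}{i}&\text{if } i>n-b+1.
\end{cases}
$$
The tangent cone has the same Betti numbers; see \cite{SZ} and \cite[Proposition~2.5]{HS}.

\medskip

The purpose of this article is to show that this formula holds, as an upper bound, for every numerical semigroup. For progressions of difference one, this is the following conjecture of Herzog and Stamate:

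\medskip

\begin{center}
\begin{tabular}{p{11cm}}\it
The Betti numbers of the tangent cone of a numerical semigroup ring do not exceed those of the semigroup generated by all the integers between its smallest and its largest minimal generator.
\end{tabular}
\end{center}

\medskip

It is \cite[Conjecture~2.4]{HS} for the first Betti number. The version for all Betti numbers is suggested in \cite{HS} and stated as a conjecture in \cite{LTV}. It is closely tied to the {\it width} $w$ of the semigroup, which is the difference between those two generators. Vu's periodicity theorem \cite{vu}, and its analogue for tangent cones in \cite{HS}, imply that the Betti numbers are bounded by some function of $w$. The bound $\binom{w+1}{2}$ for the number of equations of the tangent cone is \cite[Conjecture~2.1]{HS}, and the bound $i\binom{w+1}{i+1}$ for the $i$-th Betti number of the semigroup ring is \cite[Conjecture~1.3]{CMS}.

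\medskip

The best earlier results that we know are as follows. Herzog and Stamate proved their conjectures for arithmetic sequences, and checked the bound $\binom{w+1}{2}$ by computer for $w\le5$. Lan, Tu and Vu \cite{LTV} settled the case of three generators. For the semigroup ring, Caviglia, Moscariello and Sammartano \cite{CMS} obtained the general bound $\binom{w}{i}(3\mathrm e)^{\sqrt{2w}}$, where $\mathrm e=2.718\ldots$, and proved the conjectured one for four generators and $w\ge40$. The survey \cite[Section~3]{MS} lists eight forms of these conjectures as open problems.

\medskip

Let $\Gamma$ be minimally generated by $m=g_0<\cdots<g_e$, let $k$ be any field, and let $G$ be the tangent cone of $k[\Gamma]$. Let $d\geq1$ be any common divisor of the numbers $g_j-m$. Put $n=\min\{(g_e-m)/d,\,m-1\}$, and take $b\in[1,n]$ with $m\equiv b\bmod n$. Our main result, Theorem~\ref{main}, states that
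$$
\beta_i(k[\Gamma])\le\beta_i(G)\le B_i(n,b)\qquad\text{for all } i\ge1 .
$$
Equality holds throughout if $e=n$. Otherwise the second inequality is strict for every $i\in[1,n]$. Taking $d=1$ gives all the conjectures above. The case of equality rests on \cite{GSS} and \cite{SZ}, and we do not construct resolutions for the remaining semigroups.

\medskip

The proof cuts $G$ by generic hyperplanes. A Koszul homology estimate of the kind used by Conca, Herzog and Hibi \cite{CHH} reduces all the inequalities to a bound on a single integer. As in \cite{CMS}, restrictions on Hilbert functions control the hyperplane sections. The main difficulty is that $G$ need not be Cohen--Macaulay, so that its torsion has to be bounded too. When the progression is long compared with $m$, we do this with the Ap\'ery set. When it is short, we realize the torsion as a subquotient of the normalization of a projective monomial curve modulo its coordinate ring, and apply Castelnuovo's method \cite{harris}.

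\medskip

Section~\ref{secprelim} collects the tools. Section~\ref{secmult} treats long progressions, by bounding the Betti numbers of $G$ in terms of the multiplicity. Section~\ref{secmain} treats short progressions and ends with the main theorem. The conjectures are deduced in Section~\ref{seccons}.

\section{Preliminaries}\label{secprelim}

Throughout, $\Gamma$ is a numerical semigroup with minimal generators $m=g_0<\cdots<g_e$, and $e\ge1$. The symbol $\dim$ always means dimension as a vector space, and $x_+=\max\{x,0\}$.

\subsection{Tangent cones and arithmetic sequences}

Let $\fm=(t^{g_0},\ldots,t^{g_e})\subset k[\Gamma]$ and $G=\bigoplus_h\fm^h/\fm^{h+1}$. Both $k[\Gamma]$ and $G$ are quotients of $R=k[X_0,\ldots,X_e]$, with $X_j$ corresponding to $t^{g_j}$, and their Betti numbers are taken over $R$. It is standard that $\beta_i(k[\Gamma])\le\beta_i(G)$; see, e.g., \cite[Section~1]{MS}. We give $R$ the standard grading.

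The {\it order} $\ord(\gamma)$ of $\gamma\in\Gamma$ is the largest number of terms in an expression of $\gamma$ as a sum of generators. The classes of the $t^\gamma$ with $\ord(\gamma)=h$ form a basis of $G_h$. Since $\ord(\gamma+m)>\ord(\gamma)$, elements of the same order are incongruent modulo $m$. So $\dim G_h\le m$ for all $h$, and equality holds for $h\gg0$ because $m$ is the multiplicity. The variables $X_1,\ldots,X_e$ are nilpotent in $G$, as $\ord(mg_j)\ge g_j>m$ for $j\geq1$.

\begin{theorem}[{\cite[Theorem~4.1]{GSS}, \cite{SZ}, \cite[Proposition~2.5]{HS}}]\label{gss}
If the minimal generators of $\Gamma$ are $m,m+d,\ldots,m+nd$, and $m\equiv b\bmod n$ with $b\in[1,n]$, then $\beta_i(k[\Gamma])=\beta_i(G)=B_i(n,b)$ for all $i\ge1$.
\end{theorem}

Using $i\binom ni=(n+1-i)\binom{n}{i-1}=n\binom{n-1}{i-1}$, one reads from the definition that for $i\in[1,n]$,
\begin{equation}\label{range}
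i\binom{n}{i+1}+\binom{n-1}{i-1}\le B_i(n,b)\le i\binom{n}{i+1}+n\binom{n-1}{i-1}=i\binom{n+1}{i+1},
\end{equation}
and that the second inequality is an equality exactly when $b=1$; compare \cite[Proposition~2.7]{HS}. For $i>n$ one has $B_i(n,b)=0$.

\subsection{Generic hyperplane sections}

Let $Y$ be a finitely generated graded $R$-module, and $y$ a linear form with $\dim Y/yY<\infty$. Then $\dim Y_h$ takes a constant value $\mult(Y)$ for $h\gg0$. Summing the differences $\dim Y_h-\dim Y_{h-1}$ gives
\begin{equation}\label{euler}
\dim(0:_Yy)=\dim Y/yY-\mult(Y).
\end{equation}

Enlarging the field does not change Betti numbers. We therefore assume that $k=k_0(z_{ij}:0\le i,j\le e)$, where $k_0$ is infinite and the $z_{ij}$ are indeterminates.

\begin{notation}
Set $\ell_i=\sum_jz_{ij}X_j$ and $Q^j=G/(\ell_0,\ldots,\ell_j)G$, and define
$$
\alpha=\dim(0:_G\ell_0),\qquad p_h=\sum_{j=1}^e\dim Q^j_h,\qquad p=\sum_{h\ge2}p_h,\qquad \eps=\alpha+p .
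$$
\end{notation}

The rank of a matrix cannot increase under specialization. Hence, for any linear forms $y_0,\ldots,y_j$ with coefficients in $k_0$,
\begin{equation}\label{semicont}
\dim Q^j_h\le\dim\,(G/(y_0,\ldots,y_j)G)_h .
\end{equation}
As $\dim G/X_0G<\infty$, the numbers just defined are finite.

Given $h\ge1$, write an integer $v\geq 1$ as $v=\sum_{i=r}^h\binom{n_i}{i}$ with $n_h>\cdots>n_r\ge r\ge1$, and put
$$
v^\hh=\sum_i\binom{n_i+1}{i+1},\qquad v_\hh=\sum_i\binom{n_i-1}{i},\qquad 0^\hh=0_\hh=0 .
$$
Both are nondecreasing functions of $v$, and $v_\hh=0$ for $v\le h$. We use three classical theorems. In the first two, $Q$ is a standard graded algebra over an infinite field.
\begin{itemize}
\item (Macaulay; see \cite[Theorem~4.2.10]{BH}) $\dim Q_{h+1}\le(\dim Q_h)^\hh$.
\item (Green \cite{green}; see \cite[Theorem~4.2.12]{BH}) $\dim(Q/yQ)_h\le(\dim Q_h)_\hh$ for a general linear form $y$. By specialization, this applies to each step of $G,Q^0,Q^1,\ldots,Q^e$.
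\item (Lov\'asz \cite[Problem~13.31]{lovasz}) If $x\ge h$ is real and $v\ge\binom xh$, then $\sum_i\binom{n_i}{i-1}\ge\binom{x}{h-1}$.
\end{itemize}
The first two parts of the next lemma are known real-variable forms of these bounds; compare \cite{BFS}.

\begin{lemma}\label{binom}
Let $h\ge2$ and $v\geq 1$ be integers, and let $x\ge h$ be real.
\begin{enumerate}
\item If $v_\hh\ge\binom xh$, then $v\ge\binom{x+1}{h}$.
\item If $v=\binom xh$, then $v^\hh\le\binom{x+1}{h+1}=\frac{x+1}{h+1}\,v$.
\item $p_h\le(\dim Q^1_h)^\hh$.
\end{enumerate}
\end{lemma}

\begin{proof}
The indices with $n_i>i$ form a final segment of $[r,h]$. Write $\sum'$ for the sum over them. Then $v_\hh=\sum'\binom{n_i-1}{i}$ and $v^\hh-v=\sum'\binom{n_i}{i+1}$ are the expansions of these numbers in degrees $h$ and $h+1$.

(1) By Lov\'asz's theorem, $v-v_\hh\ge\sum'\binom{n_i-1}{i-1}\ge\binom{x}{h-1}$.

(2) If $v^\hh-v>\binom{x}{h+1}$, then $v^\hh-v=\binom{x'}{h+1}$ with $x'\ge h+1$ and $x'>x$. Lov\'asz's theorem gives $v\ge\sum'\binom{n_i}{i}\ge\binom{x'}{h}>v$, a contradiction.

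(3) The expansions above show that $v^\hh=v+(v_\hh)^\hh$. By Green's theorem, $(\dim Q^j_h)^\hh\ge\dim Q^j_h+(\dim Q^{j+1}_h)^\hh$. Now iterate.
\end{proof}

\subsection{Koszul homology}

Let $y$ be a linear form, $\mathbf y$ a sequence of $r$ further linear forms, and $Y$ a graded $R$-module. The Koszul complex of $y$ on $Y$ has homology $Y/yY$ and $0:_Yy$. Tensoring it with the Koszul complex of $\mathbf y$ gives
\begin{equation}\label{koszul}
\dim H_i(y,\mathbf y;Y)\le\dim H_i(\mathbf y;Y/yY)+\dim H_{i-1}(\mathbf y;0:_Yy).
\end{equation}
Moreover $\dim H_i(\mathbf y;Y)\le\binom ri\dim Y$. So if $Y$ is a finitely generated graded module over a polynomial ring whose linear forms have a basis $y_0,\ldots,y_r$, then
\begin{equation}\label{annihilator}
\beta_i(Y)\le\sum_{j=0}^r\binom{r-j}{i-1}\dim\big(0:_{Y/(y_0,\ldots,y_{j-1})Y}y_j\big)\qquad(i\ge1).
\end{equation}
This is the bound by annihilator numbers of \cite{CHH}. We will also use the identity
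\begin{equation}\label{hockey}
\sum_{j=1}^nj\binom{j-1}{i-1}=i\binom{n+1}{i+1}.
\end{equation}

\begin{proposition}\label{reduction}
For all $i\ge1$, one has $\beta_i(G)\le i\binom{e+1}{i+1}+\eps\binom{e}{i-1}$. Consequently, if $n>e$ and
$$\eps\le(e+1)+(e+2)+\cdots+n,$$
then $\beta_i(G)\le i\binom{n+1}{i+1}$. If the inequality for $\eps$ is strict, so is the conclusion for all $i\in[1,n]$.
\end{proposition}

\begin{proof}
Apply (\ref{annihilator}) to $G$ and $\ell_0,\ldots,\ell_e$. The annihilator for $j=0$ has dimension $\alpha$. For $j\ge1$ the algebra $Q^{j-1}$ is finite dimensional, so the annihilator has dimension $\dim Q^j=(e+1-j)+\dim Q^j_{\ge2}$. The first claim follows from (\ref{hockey}). The others follow from (\ref{hockey}) too, since $\binom{e}{i-1}\le\binom{j-1}{i-1}$ for $j>e$, and $\binom{n-1}{i-1}>0$ for $i\le n$.
\end{proof}

\section{A bound in terms of the multiplicity}\label{secmult}

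A Cohen--Macaulay ring of multiplicity $m$ has $\beta_i\le i\binom{m}{i+1}$; see \cite{valla} and \cite[Section~2]{CMS}. In this section we prove the same bound for $G$, whether or not it is Cohen--Macaulay. Put
$$c=m-1-e\geq0,\qquad q=\dim Q^1_2 .$$

For $\gamma\in\Gamma$, let $\omega(\gamma)$ be the least element of $\Gamma$ congruent to $\gamma$ modulo $m$. These $m$ elements form the {\it Ap\'ery set}, which indexes a monomial basis of $k[\Gamma]/(t^m)$. Define
$$
\zeta(\gamma)=\ord(\gamma)-\frac{\gamma-\omega(\gamma)}{m}.
$$
This function is nondecreasing along each residue class. Call $\gamma$ a {\it jump} if $\gamma=\omega(\gamma)$ or $\zeta(\gamma)>\zeta(\gamma-m)$. The jumps index a basis of $G/X_0G$. This is the information recorded by the Ap\'ery table of \cite{CZ}.

\begin{lemma}\label{rank}
For every $\gamma\in\Gamma$, one has $\zeta(\gamma)\le c+1-q$. In particular, $q\le c$.
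\end{lemma}

\begin{proof}
Write $\gamma=\gamma_1+\cdots+\gamma_h$ as a sum of $h=\ord(\gamma)$ generators. For $i\in[0,h]$ set $\sigma_i=\gamma_1+\cdots+\gamma_i$, $\omega_i=\omega(\sigma_i)$ and $\zeta_i=i-(\sigma_i-\omega_i)/m$. Then $\zeta_0=0$, $\zeta_h=\zeta(\gamma)$, and
$$
\zeta_i-\zeta_{i-1}=1-\frac{\omega_{i-1}+\gamma_i-\omega_i}{m}\le1,
$$
with equality only if $\omega_i=\omega_{i-1}+\gamma_i$. For $r\in[1,\zeta(\gamma)]$, let $i(r)$ be the first index at which $\zeta_i=r$, and put $u_r=\omega_{i(r)-1}$ and $v_r=\omega_{i(r)}$. Then $v_r-u_r$ is a generator, and it is not $m$ because $v_r$ is in the Ap\'ery set. Now $\omega_i=(\sigma_i-im)+\zeta_im$, the numbers $\sigma_i-im$ are nondecreasing, and $\zeta_{i(r+1)-1}=\zeta_{i(r)}=r$. It follows that
$$u_1<v_1\le u_2<v_2\le\cdots .$$

Let $y=t^{g_1}+\cdots+t^{g_e}$ act on $k[\Gamma]/(t^m)$. The coefficient of $t^{v_{r'}}$ in $yt^{u_r}$ is $1$ if $r'=r$, and $0$ if $r'<r$. So $y$ has rank at least $\zeta(\gamma)$, that is,
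$$\zeta(\gamma)\le m-\dim k[\Gamma]/(t^m,y).$$
The elements $t^m$ and $y$ are linearly independent modulo $\fm^2$, so $(t^m,y)\cap\fm^2=(t^m,y)\fm$. Hence $k[\Gamma]/((t^m,y)+\fm^3)$ has the same dimension as the part of $G/(X_0,X_1+\cdots+X_e)G$ of degree at most $2$. By (\ref{semicont}), this is at least $e+q$. Thus $\zeta(\gamma)\le m-e-q=c+1-q$. The last claim follows from $\zeta(g_1)=1$.
\end{proof}

\begin{lemma}\label{alphamult}
One has $\displaystyle\alpha\le\sum_{j=1}^{c-q}(m-1-2j)_+$.
\end{lemma}

\begin{proof}
For a residue class modulo $m$, let $\mu+1$ be its number of jumps. By (\ref{euler}) and (\ref{semicont}), $\alpha\le\dim G/X_0G-m$, which is the sum of the numbers $\mu$ over all classes. The class of $0$ has $\mu=0$. In any other class, $\zeta$ is at least $1$ at the first jump. So the last jump $\gamma$ of that class satisfies
$$
\zeta(\gamma)\ge\mu+1,\qquad \ord(\gamma)=\zeta(\gamma)+\frac{\gamma-\omega(\gamma)}m\ge2\mu+1 .
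$$
The first inequality and Lemma~\ref{rank} give $\mu\le c-q$. It remains to show that, for $j\ge1$, at most $(m-1-2j)_+$ classes have $\mu\ge j$.

Suppose that $\gamma$ is the last jump of its class, and that $\gamma=\gamma'+\gamma''$ with $\ord(\gamma)=\ord(\gamma')+\ord(\gamma'')$. If $\gamma'$ were not a jump, $\gamma$ would not be one either. If $\ord(\gamma'+rm)>\ord(\gamma')+r$ for some $r>0$, the same would hold for $\gamma$. So $\gamma'$ is also the last jump of its class.

Now if some class has $\mu\ge j$, its last jump has order at least $2j+1$. The partial sums of a longest expression of it provide last jumps of orders $0,1,\ldots,2j$. These lie in $2j+1$ distinct classes, all with $\mu<j$.
\end{proof}

\begin{lemma}\label{pmult}
Let $h\ge2$. If $p_h\ne0$, then $\binom{h+2}{2}\le m$ and
$$p_h\le\min\Big\{q,\frac m3\Big\}\cdot\frac{2m}{(h+1)(h+2)}.$$
\end{lemma}

\begin{proof}
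Since $Q^1_h\neq0$, we can write $\dim Q^1_h=\binom{\kappa+h-2}{h}$ with $\kappa=\kappa_h\ge2$ real. Two applications of Green's theorem and Lemma~\ref{binom}~(1) give
$$m\ge\dim G_h\ge\binom{\kappa+h}{h}\ge\binom{h+2}{2}.$$
By Lemma~\ref{binom}~(2) and (3),
$$
p_h\le\binom{\kappa+h-1}{h+1}=\frac{\kappa(\kappa-1)}{(h+1)(h+\kappa)}\binom{\kappa+h}{h}\le\theta\cdot\frac{2m}{(h+1)(h+2)},
$$
where $\theta=\binom\kappa2\frac{h+2}{h+\kappa}$. Macaulay's theorem and Lemma~\ref{binom}~(2) show that $\kappa_h\le\kappa_{h-1}\le\cdots\le\kappa_2$. Hence $\theta\le\binom{\kappa_2}{2}=q$. Also
$$
m\ge\binom{\kappa+2}{2}\prod_{i=3}^h\frac{\kappa+i}{i}\ge\binom{\kappa+2}{2}\prod_{i=3}^h\frac{i+2}{i+1}=\binom{\kappa+2}{2}\frac{h+2}{4}.
$$
Since $\theta\le\binom\kappa2\frac{h+2}{\kappa+2}$, we get
$$\frac\theta m\le\frac{4\kappa(\kappa-1)}{(\kappa+2)^2(\kappa+1)}<\frac13,$$
because $(\kappa+2)^2(\kappa+1)-12\kappa(\kappa-1)=\kappa(\kappa^2-7\kappa+20)+4>0$.
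\end{proof}

\begin{theorem}\label{multiplicity}
For all $i\ge1$, one has $\beta_i(G)\le i\binom{m}{i+1}$. If $e=m-1$, equality holds for both $G$ and $k[\Gamma]$. If $e<m-1$, the inequality is strict for every $i\in[1,m-1]$.
\end{theorem}

\begin{proof}
If $c=0$, then $q=0$ and $\alpha=p=0$, so the inequality follows from Proposition~\ref{reduction}. In this case $k[\Gamma]/(t^m)\cong k[X_1,\ldots,X_e]/(X_1,\ldots,X_e)^2$, whose Betti numbers are $i\binom{m}{i+1}$. This gives the equalities.

Let $c\ge1$. By Proposition~\ref{reduction} with $n=m-1$, it suffices to show that $\eps<T:=\sum_{j=1}^c(m-j)$. If $q=0$, then $p=0$ and this follows from Lemma~\ref{alphamult}.

Assume $q\ge1$, and let $r=\min\{q,\lceil m/3\rceil\}$. Since $r\le q\le c$, Lemma~\ref{alphamult} gives
$$
T-\alpha\ge\sum_{j=1}^r(m-j)+\sum_{j=1}^{c-r}\big[(m-r-j)-(m-1-2j)_+\big].
$$
As $m-r-j>0$, the bracket is at least $\min\{j+1-r,0\}$. Therefore
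$$
T-\alpha\ge rm-\binom{r+1}{2}-\binom{r-1}{2}=r(m-r+1)-1>\frac23rm-1,
$$
where we used $r-1<m/3$. On the other hand, $p_h\ne0$ implies $h\le m-2$, so Lemma~\ref{pmult} gives
$$
p\le rm\sum_{h=2}^{m-2}\frac{2}{(h+1)(h+2)}=\frac23rm-2r<T-\alpha .\qedhere
$$
\end{proof}

\section{Comparison with an arithmetic sequence}\label{secmain}

Up to Proposition~\ref{onehole}, $d$ denotes the greatest common divisor of the numbers $g_j-m$. Write $g_j=m+ds_j$ and
$$S=\{0=s_0<s_1<\cdots<s_e=w\}.$$
The $s_j$ have no common factor, and $\gcd(m,d)=1$. The elements of $[0,w]\setminus S$ are the {\it holes}, and $c$ now denotes their number $w-e$. We assume that
$$w<m\qquad\text{and}\qquad c\ge1 .$$
Then $e\ge2$, since $e=1$ would force $w=1$. For an integer $x$, put
$$
\pi(x)=\sum_{h\ge0}\big(x-h(e-1)\big)_+ .
$$
This function is nondecreasing, vanishes for $x\le0$, and satisfies $\pi(x)=x+\pi(x-e+1)$ for $x\ge0$. The number $\pi(c)$ is Castelnuovo's bound for the genus of a curve of degree $w$ in $\mathbb P^e$.

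\subsection{The projective curve}

Inside $k[u^{\pm1},t]$, graded by the degree in $u$, consider
$$
A=k[ut^s:s\in S]\ \subseteq\ V=\bigoplus_{0\le s\le hw}k\,u^ht^s,\qquad \xi=u^{-d}t^m,\qquad N=\sum_{j\ge1}\xi^jA .
$$
Let $X_j$ act as $ut^{s_j}$. Then $V$ is a finitely generated $R$-module. The surjection $A\to G$ sends $u^ht^s$ to the class of $t^{hm+ds}$ in $G_h$. This class is zero exactly when $hm+ds=h'm+ds'$ for some $u^{h'}t^{s'}\in A$ with $h'>h$. Since $\gcd(m,d)=1$, this means that $(h',s')=(h+jd,s-jm)$ with $j\ge1$. Hence
\begin{equation}\label{GasQuotient}
G=A/(A\cap N)\ \subseteq\ k[u^{\pm1},t]/N .
\end{equation}

Write $\ell_0=uf$, with $f=\sum_jz_{0j}t^{s_j}$, and let $L=k[t]/(f)$. Setting $u=1$ identifies $(V/\ell_0V)_h$ with $L$ for every $h\ge1$, compatibly with multiplication.

The next lemma is Castelnuovo's growth estimate, in a form valid for modules and in every characteristic. We deduce it from the following theorem of Hou, Leung and Xiang \cite{HLX}. If $L/k$ is a finite separable field extension and $U,U'\subseteq L$ are nonzero subspaces, then the span $UU'$ of their products satisfies
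$$\dim UU'\ge\dim U+\dim U'-\dim F,$$
where $F$ is the intermediate field $\{x\in L:xUU'\subseteq UU'\}$.

\begin{lemma}\label{growth}
The algebra $L$ is a field. If $M$ is a graded $A$-submodule of $V$ containing $A$, and $\dim V_1/M_1\le x$, then $\dim V/(M+\ell_0V)\le\pi(x)$.
\end{lemma}

\begin{proof}
Write $z_j=z_{0j}$ and $k=k'(z_0,\ldots,z_e)$, where $k'$ is generated over $k_0$ by the other indeterminates. The polynomial $f$ is monic of degree one in $z_0$, so it is irreducible over $k$ by Gauss's lemma. It is separable, because the $s_j$ have no common factor. Let $\tau\in L$ be the class of $t$. Then $L=k'(\tau,z_1,\ldots,z_e)$ is purely transcendental of degree $e+1$ over $k'$, and
$$
\frac{f(t)}{t-\tau}=\sum_{j=1}^ez_j\,\frac{t^{s_j}-\tau^{s_j}}{t-\tau}.
$$
The right side is a linear form in $z_1,\ldots,z_e$. Its coefficients are coprime in $k'(\tau)[t]$, again because the $s_j$ have no common factor. By Gauss's lemma, it is irreducible in $L[t]$. It follows that there is no field strictly between $k$ and $L$: the minimal polynomial of $\tau$ over such a field, divided by $t-\tau$, would be a nonconstant proper factor of $f/(t-\tau)$.

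The image of $A_1$ in $L$ has dimension $e$. By the theorem just quoted, multiplying a nonzero subspace of $L$ by this image either fills $L$ or raises the dimension by at least $e-1$. So the image of $M_h$ in $L$ has codimension at most $(x-(h-1)(e-1))_+$ for $h\ge1$. Since $M_0=V_0$, the claim follows by summing over $h$.
\end{proof}

\begin{lemma}\label{section}
One has $\dim Q^1_{\ge2}\le c+\pi(c)$, and the inequality is strict unless $1$ and $w-1$ both lie in $S$. If $e=2$, then $\dim Q^1_{\ge2}\le c$.
\end{lemma}

\begin{proof}
Let $D=V/A$. By Lemma~\ref{growth} and (\ref{euler}), $\dim(0:_D\ell_0)\le\pi(c)-\mult(D)$. The snake lemma gives an exact sequence
$$
0\to(0:_D\ell_0)(-1)\to A/\ell_0A\to V/\ell_0V\to D/\ell_0D\to0,
$$
whose two end terms are finite dimensional. So $(A/\ell_0A)_h=L$ for $h\gg0$. The form $\ell_1$ has nonzero image in the field $L$, so it is a nonzerodivisor on $V/\ell_0V$. Its annihilator in $A/\ell_0A$ therefore lies in the first term. By (\ref{euler}),
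$$
\dim Q^1\le\dim A/(\ell_0,\ell_1)A\le w+\pi(c)-\mult(D).
$$
Subtracting $\dim Q^1_{\le1}=e$ gives the inequality. If $1\notin S$, then $u^ht\notin A$ for all $h\geq1$, and if $w-1\notin S$, then $u^ht^{hw-1}\notin A$. In both cases $\mult(D)\ge1$. Finally, if $e=2$, then $A$ is a hypersurface ring of degree $w$, so $\dim A/(\ell_0,\ell_1)A=w$.
\end{proof}

The key point is that the same growth estimate controls the torsion of $G$.

\begin{lemma}\label{torsion}
If $e\ge3$, then $\alpha\le\pi(c-2)$. If $e=2$, then $\alpha\le\pi(c-1)$.
\end{lemma}

\begin{proof}
Let $H\subset G$ consist of the elements killed by a power of $X_0$. It is spanned by monomials, and it contains $0:_G\ell_0$ because $X_1,\ldots,X_e$ are nilpotent. Let $u^ht^s\in A$ represent an element of $H$. Then $u^{h'}t^s\in N$ for some $h'$, so $s\ge m$. Since $s\le hw$ and $w<m$, we have $0\le s-m\le(h+d-2)w$, and thus
$$u^ht^s=\xi u^2\cdot u^{h+d-2}t^{s-m}\in\xi u^2V .$$
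By (\ref{GasQuotient}), $H$ is a submodule of $(\xi u^2V+N)/N$. Up to a shift of degrees, this module is
$$
Y=V/M,\qquad\text{where}\quad M=\{v\in V:\xi u^2v\in N\}.
$$
Hence $\alpha\le\dim(0:_Y\ell_0)$.

Let $\theta$ be the number of holes that are sums of three elements of $S$ (recall that $0\in S$). Let $\nu$ be the number of holes outside the semigroup $\langle S\rangle$. The module $M$ contains every $v\in V$ with $u^2v\in A$. So $A\subseteq M$ and $\dim V_1/M_1\le c-\theta$. If $s$ is a hole outside $\langle S\rangle$ and $h\ge1$, then $\xi u^{h+2}t^s$ is not in $\xi A$, and it is not in $\xi^jA$ for $j\ge2$ because $s<m$. So $u^ht^s\notin M$. As $M$ is spanned by monomials, $\mult(Y)\ge\nu$. Lemma~\ref{growth} and (\ref{euler}) now give
$$\alpha\le\pi(c-\theta)-\nu .$$

Write a hole lying in $\langle S\rangle$ as a sum of as few elements of $S$ as possible. Its partial sums with at least two terms are distinct holes lying in $\langle S\rangle$. So each of the two smallest holes in $\langle S\rangle$ needs at most three terms, and $\min\{2,c-\nu\}\le\theta\le c-\nu$. If $\theta\ge2$, then $\alpha\le\pi(c-2)$. Otherwise $c-\theta=\nu$, and $\alpha\le\pi(\nu)-\nu=\pi(\nu-e+1)\le\pi(c-e+1)$. Both claims follow.
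\end{proof}

\subsection{Two or more holes}

\begin{proposition}\label{twoholes}
If $c\ge2$, then $\beta_i(G)\le i\binom{w}{i+1}$ for all $i\ge1$.
\end{proposition}

\begin{proof}
By Proposition~\ref{reduction} with $n=w-1$, it suffices to show that
$$\eps\le T(c):=(e+1)+\cdots+(w-1)=(c-1)e+\binom c2 .$$

\smallskip\noindent{\it Case $e=2$.}
Here $p=\dim Q^1_{\ge2}\le c$ and $\alpha\le\pi(c-1)=\binom c2$, by Lemmas~\ref{section} and~\ref{torsion}. Since $c\le2(c-1)$, we are done.

\smallskip\noindent{\it Case $e=3$.}
Here $p=\dim Q^1_{\ge2}+\dim Q^2_{\ge2}$, and $Q^2$ is a quotient of a polynomial ring in one variable. If $Q^2_{c+1}\ne0$, Green's theorem gives $\dim Q^1_h\ge h+1$ for all $h\in[2,c+1]$. Then $\dim Q^1_{\ge2}\ge c(c+5)/2>c+\binom{c+1}2\ge c+\pi(c)$, contrary to Lemma~\ref{section}. So $\dim Q^2_{\ge2}\le c-1$.

If $S\ne\{0,1,w-1,w\}$, the inequality of Lemma~\ref{section} is strict. If $S=\{0,1,w-1,w\}$, the quadric $X_0X_3-X_1X_2$ vanishes in $G$, so $Q^2_{\ge2}=0$. In both cases $p\le2c+\pi(c)-2$. Since $\alpha\le\pi(c-2)=\pi(c)-c$ and $\pi(c)=\lfloor(c+1)^2/4\rfloor$, we get
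$$\eps\le2\lfloor(c+1)^2/4\rfloor+c-2 .$$
For $c=2$ this is $4=T(2)$. For $c\ge3$ it is at most $(c^2+4c-3)/2\le(c^2+5c-6)/2=T(c)$.

\smallskip\noindent{\it Case $e\ge4$ and $c=2$.}
Here $\alpha=0$ and $\dim Q^1_{\ge2}\le4$. For $v\le4$ and $h\ge2$, one has $v^\hh=v$ if $v\le h$, and $v^\hh=v+1$ otherwise. At most one degree $h\geq2$ has $\dim Q^1_h>h$. So Lemma~\ref{binom}~(3) gives $\eps\le5\le e+1=T(2)$.

\smallskip\noindent{\it Case $e\ge4$ and $c\ge3$.}
Since $\dim Q^1_h\le\binom{e+h-2}{h}$, Lemma~\ref{binom}~(2) and (3) give
$$p_h\le\frac{e+h-1}{h+1}\dim Q^1_h\le\frac{e+1}{3}\dim Q^1_h\qquad(h\ge2).$$
By Lemmas~\ref{section} and~\ref{torsion}, it is enough to prove that
$$
\Phi(c):=T(c)-\pi(c-2)-\frac{e+1}{3}\big(c+\pi(c)\big)\ge0 .
$$
Fix $e$. We have $\Phi(3)=(2e+3)-1-2(e+1)=0$. Put $r=\lfloor c/(e-1)\rfloor$. Then $\pi(c+1)-\pi(c)=r+1$ and $\pi(c-1)-\pi(c-2)\le r+1$, so
$$
\Phi(c+1)-\Phi(c)\ge e+c-(r+1)-\frac{e+1}{3}(r+2)=c+\frac{e-5}{3}-\frac{e+4}{3}\,r .
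$$
This is positive if $r=0$. If $r\ge1$, then $c\ge r(e-1)$ shows that it is at least $\frac{2e-7}{3}r+\frac{e-5}{3}\ge e-4\ge0$.
\end{proof}

\subsection{One hole}

When $c=1$ the margin is too small for Proposition~\ref{reduction}, and the residue of $m$ modulo $w$ comes into play.

\begin{proposition}\label{onehole}
Let $c=1$, and write $m=aw+b$ with $b\in[1,w]$. Then $\beta_i(G)<B_i(w,b)$ for all $i\in[1,w]$.
\end{proposition}

\begin{proof}
We have $w=e+1\ge3$ and $a\ge1$. Let $r$ be the hole. By Lemma~\ref{torsion}, $\alpha=0$. So $G$ is Cohen--Macaulay and $X_0$ is a nonzerodivisor. Put
$$C=G/X_0G,\qquad \overline C=C/X_eC,\qquad Z=0:_CX_e .$$
Then $\overline C$ and $Z$ are modules of the same dimension over the polynomial ring in the $w-2$ variables $X_1,\ldots,X_{e-1}$. Writing $\beta'$ for Betti numbers over this ring, (\ref{koszul}) gives
\begin{equation}\label{split}
\beta_i(G)\le\beta'_i(\overline C)+\beta'_{i-1}(Z).
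\end{equation}

Consider $V$ as a module over $k[X_0,X_e]=k[u,ut^w]$. Every monomial $u^ht^s\in V$ with $s\not\equiv r\bmod w$ is a multiple of $1$ or of one of $X_1,\ldots,X_{e-1}$. The monomials of $A$ with $s\equiv r$ are the multiples of
\begin{itemize}
\item $u^2t^r$ and $u^2t^{r+w}$, if $2\le r\le w-2$;
\item $u^2t^{w+1}$, if $r=1$;
\item $u^2t^{w-1}$, if $r=w-1$.
\end{itemize}
Thus $\overline C_{\ge3}=0$, $\dim\overline C_2\le2$ and $\dim Z=\dim\overline C\le w+1$. By Green's theorem, a general hyperplane section of $\overline C$ vanishes in degree $2$. So (\ref{annihilator}) and (\ref{hockey}) give $\beta_i'(\overline C)\le i\binom{w-1}{i+1}$.

Let $\lambda$ be the least value of $\dim Z/yZ$, where $y$ is a nonzero linear form in $X_1,\ldots,X_{e-1}$. By (\ref{koszul}), $\beta'_{i-1}(Z)\le\lambda\big[\binom{w-3}{i-1}+\binom{w-3}{i-2}\big]=\lambda\binom{w-2}{i-1}$. Hence
\begin{equation}\label{lambda}
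\beta_i(G)\le i\binom{w-1}{i+1}+\lambda\binom{w-2}{i-1}=i\binom{w}{i+1}+(\lambda-w+1)\binom{w-2}{i-1}.
\end{equation}
If $b=1$, the result follows from $\lambda\le w+1$ and the case of equality in (\ref{range}), since $w\ge3$.

Let $b\ge2$. We claim that $\lambda\le w$. We may assume that $\dim\overline C=w+1$. Then $2\le r\le w-2$, and $u^2t^{r+w}$ is nonzero in $G$. In this case $ut^r$ is the only monomial of $V$ outside $A$, so a monomial $u^ht^s$ of $A$ lies in $N$ exactly when $s\ge m$. Therefore $r+w<m$, and $v=u^at^{m-w}$ belongs to $A$. We have $X_ev=u^{a+1}t^m\in N$, so $v$ defines an element of $Z$. But $X_{e-1}v=u^{a+1}t^{m-1}$ is not in $N$, and it is not in $X_0A$ because $m-1>aw$. So $X_{e-1}Z\ne0$, which proves the claim.

Now (\ref{lambda}) gives $\beta_i(G)\le i\binom{w}{i+1}+\binom{w-2}{i-1}$. By (\ref{range}), this is less than $B_i(w,b)$ for $i\in[2,w]$. Since $B_1(w,b)=\binom w2+w-b+1$, it is also less than $B_i(w,b)$ for $i=1$ and $b<w$.

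It remains to treat $i=1$ and $b=w$. Here $X_e^{a+1}=u^{a+1}t^m\in N$, so $X_e^a$ defines an element of $Z$. The $w-2$ monomials $X_jX_e^a=u^{a+1}t^{aw+s_j}$, $j\in[1,e-1]$, are linearly independent in $C$, because $aw<aw+s_j<m$. So $\beta'_0(Z)\le\dim\overline C-(w-2)$. This is at most $3$ if $w\ge4$, and at most $2$ if $w=3$, since then $r\in\{1,w-1\}$. In either case $\beta_0'(Z)\le w-1$, and (\ref{split}) gives $\beta_1(G)\le\binom{w-1}{2}+w-1=\binom w2<B_1(w,w)$.
\end{proof}

\subsection{The main theorem}

We now drop the assumptions made at the start of this section. Let $d\geq1$ be any common divisor of the numbers $g_j-m$, and put
$$
\tG_d=\langle m,m+d,m+2d,\ldots,g_e\rangle,\qquad n=\min\Big\{\frac{g_e-m}{d},\,m-1\Big\}.
$$
Since $\gcd(m,d)=1$, the term $m+jd$ is a sum of two or more terms of the progression exactly when $j\ge m$. So $\tG_d$ is minimally generated by the arithmetic sequence $m,m+d,\ldots,m+nd$. The $g_j$ are distinct terms of the progression and are incongruent modulo $m$, so $e\le n$.

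\begin{theorem}\label{main}
Let $k$ be any field, let $\Gamma$ be a numerical semigroup with minimal generators $m=g_0<\cdots<g_e$, $e\ge1$, and let $G$ be the tangent cone of $k[\Gamma]$. Let $d$, $n$ and $\tG_d$ be as above, and let $b\in[1,n]$ satisfy $m\equiv b\bmod n$. Then
$$
\beta_i(k[\Gamma])\le\beta_i(G)\le\beta_i(k[\tG_d])=B_i(n,b)\qquad\text{for all }i\ge1 .
$$
If $e=n$, equality holds throughout. If $e<n$, then $\beta_i(G)<B_i(n,b)$ for every $i\in[1,n]$.
\end{theorem}

\begin{proof}
The equality $\beta_i(k[\tG_d])=B_i(n,b)$ is Theorem~\ref{gss}. If $n=m-1$, then $b=1$ and $B_i(n,b)=i\binom{m}{i+1}$, so the statement is Theorem~\ref{multiplicity}.

Assume that $n<m-1$, so that $g_e=m+nd$. If $e=n$, then $\Gamma=\tG_d$ and Theorem~\ref{gss} applies. Let $e<n$. Then $\beta_i(G)=0$ for $i>n$, so let $i\in[1,n]$. Let $d_0$ be the greatest common divisor of the $g_j-m$, and put $w=(g_e-m)/d_0$. Then $e\le w\le n<m$.

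If $w=n$, then $\beta_i(G)<B_i(n,b)$ by Proposition~\ref{onehole} when $w-e=1$, and by Proposition~\ref{twoholes} and (\ref{range}) when $w-e\ge2$. If $w<n$, the same results, together with Theorem~\ref{gss} when $e=w$, give
$$\beta_i(G)\le i\binom{w+1}{i+1}\le i\binom{n}{i+1}<B_i(n,b).\qedhere$$
\end{proof}

\section{Consequences}\label{seccons}

The semigroup $\tG_1=\langle g_0,g_0+1,\ldots,g_e\rangle$ is the {\it interval completion} of $\Gamma$. Theorems~\ref{main} and~\ref{gss} with $d=1$ prove the conjecture quoted in the introduction, and in particular \cite[Conjecture~2.4]{HS}.

\begin{theorem}\label{interval}
Let $\widetilde G$ be the tangent cone of $k[\tG_1]$. For all $i$,
$$\beta_i(k[\Gamma])\le\beta_i(G)\le\beta_i(\widetilde G)=\beta_i(k[\tG_1]).$$
Moreover, $\beta_i(G)=\beta_i(\widetilde G)\ne0$ for some $i\ge1$ if and only if $\Gamma=\tG_1$ or $\Gamma$ has maximal embedding dimension.
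\end{theorem}

The next result contains \cite[Conjecture~2.1]{HS}, including its description of the extremal semigroups, and \cite[Conjecture~1.3]{CMS}.

\begin{theorem}\label{width}
If $\Gamma$ has width $w=g_e-g_0$, then
$$\beta_i(k[\Gamma])\le\beta_i(G)\le i\binom{w+1}{i+1}\qquad\text{for all }i\ge1 .$$
The second inequality is an equality for some $i\in[1,w]$ if and only if
$$\Gamma=\langle aw+1,aw+2,\ldots,(a+1)w+1\rangle$$
for some $a\ge1$. In that case equality holds throughout, for all $i$.
\end{theorem}

\begin{proof}
Take $d=1$ and $n=\min\{w,m-1\}$. By Theorem~\ref{main} and (\ref{range}),
$$\beta_i(G)\le B_i(n,b)\le i\binom{n+1}{i+1}\le i\binom{w+1}{i+1}.$$
For $i\in[1,w]$, equality in the third step means $n=w$. Equality in the second then means $b=1$, and in the first it means $e=n$. These three conditions describe the stated semigroups.
\end{proof}

Thus the largest number of minimal relations of a numerical semigroup of width $w$ is exactly $\binom{w+1}{2}$. Theorems~\ref{interval} and~\ref{width} answer all the problems of \cite[Section~3]{MS}.

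\begin{example}
Suppose that the minimal generators of $\Gamma$ are odd, the smallest being $11$ and the largest $19$. With $d=2$ we have $n=4$ and $b=3$, and $(\beta_1,\ldots,\beta_4)$ is bounded by $(8,12,7,2)$. For $\langle11,13,15,17,19\rangle$ all four values are attained, and for any other such semigroup none of them is. The choice $d=1$ would only give $\beta_1\le34$.
\end{example}

\begin{example}
For $\Gamma=\langle4,5,11\rangle$, the ring $G=R/(X_0X_2,X_1X_2,X_2^2,X_1^4)$ is not Cohen--Macaulay, and its Betti numbers $(\beta_1,\beta_2,\beta_3)$ are $(4,4,1)$. Here $p=0$ and $\alpha=1$, so the first bound of Proposition~\ref{reduction} is attained for every $i$. The bound of Theorem~\ref{main} with $d=1$ is $(6,8,3)$.
\end{example}

Finally, consider the translates of a fixed sequence. Their Betti numbers are eventually periodic, by \cite{GSS} for arithmetic sequences and by \cite{vu} in general, and hence bounded. We obtain an explicit bound valid for every translate.

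\begin{corollary}
Let $m_0<\cdots<m_r$ be positive integers with $r\geq1$. Let $d$ be the greatest common divisor of their differences, and put $w=(m_r-m_0)/d$. For all $j\ge0$ and $i\ge1$, the $i$-th Betti numbers of the semigroup ring of $\langle m_0+j,\ldots,m_r+j\rangle$ and of its tangent cone, taken with respect to the minimal generators, are at most $i\binom{w+1}{i+1}$.
\end{corollary}

\begin{proof}
The greatest common divisor $\delta$ of the $m_i+j$ divides $d$. After division by $\delta$, the minimal generators lie in a progression of difference $d/\delta$ with at most $w$ steps. If there is only one of them, there is nothing to prove. Otherwise apply Theorem~\ref{main} and (\ref{range}).
\end{proof}

\end{document}
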